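# Every set of spectral multiplicities occurs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the spectral multiplicity problem of ergodic theory. Every nonempty subset of $\mathbb N\cup\{\infty\}$ is the set of spectral multiplicities of a mixing probability-preserving transformation. The same holds for free mixing actions of every noncompact locally compact second countable abelian group. Every such set is also realized by a weakly mixing volume-preserving $C^\infty$ diffeomorphism, for instance of the disc.

## 1. Introduction

Let $G$ be a noncompact, locally compact, second countable abelian group. For a probability-preserving action $T$ of $G$, let $\mathcal M(T)\subset\mathbb N\cup\{\infty\}$ be the set of essential values of the multiplicity function of its Koopman representation on the orthocomplement of the constants. The *spectral multiplicity problem* asks which sets equal $\mathcal M(T)$ for an ergodic $T$. It is problem (Pr1) in Danilenko's survey [D4]. For free actions of general $G$ it is posed in [DL].

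### Previous results

For $G=\mathbb Z$, after the first examples of Oseledets and Robinson, the following sets were realized (see [D4] for the history):

* all sets containing $1$ (Kwiatkowski–Lemańczyk [KwL]);
* $\{2\}$ (Ageev, Ryzhikov), and then every $\{n\}$, which solved Rokhlin's homogeneous spectrum problem (Ageev [A]);
* all sets $n\cdot E$ with $1\in E$ (Danilenko [D1]);
* all sets containing $2$ (Katok–Lemańczyk [KaL], Danilenko [D2]);
* some families arising from tensor products, such as $\{m,n,mn\}$ (Ryzhikov [R]), certain sets of double coset numbers, and subsemigroups of $\mathbb N$.

To my knowledge, even $\{3,4\}$ was not known to be realizable.

Mixing examples were known for sets containing $1$ or $2$ [D3], for singletons [T2], and for tensor product families. Danilenko [D4] conjectured that every realizable set has a mixing realization. Partial results for flows and other groups are in [DL, DS, S].

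In the smooth category, Blanchard and Lemańczyk [BL] realized, on tori, sets that contain $1$ and are closed under least common multiples. Kunde [K] realized $\{2\}$ by Cartesian squares. A recent preprint [O] constructs a diffeomorphism of $\mathbb T^3$ with simple Lebesgue spectrum, whose powers give the finite singletons.

### New results

**Theorem A.** *For every $G$ as above and every nonempty $E\subset\mathbb N\cup\{\infty\}$, there is a free, mixing, probability-preserving action $T$ of $G$ with singular spectrum and $\mathcal M(T)=E$.*

This solves the problem and proves Danilenko's conjecture.

**Theorem B.** *Let $M$ be a compact connected smooth manifold of dimension $d\ge2$, possibly with boundary, with a nontrivial smooth circle action preserving a smooth volume. For every nonempty $E\subset\mathbb N\cup\{\infty\}$, there is a weakly mixing volume-preserving $C^\infty$ diffeomorphism $S$ of $M$ with $\mathcal M(S)=E$.*

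Both theorems are proved in a more precise form. Fix any sequence $n_1,n_2,\dots$ whose set of values is $E$. We construct an increasing generating sequence of factors $\mathcal F_0\subset\mathcal F_1\subset\cdots$, with $\mathcal F_0$ trivial, such that:

> $(\star)$ Each $\mathcal H_k=L^2(\mathcal F_k)\ominus L^2(\mathcal F_{k-1})$ is nonzero and has homogeneous multiplicity $n_k$. The maximal spectral types of the $\mathcal H_k$ are mutually singular.

Clearly $(\star)$ implies $\mathcal M=E$.

### The method

The starting point is the work of Glasner and Weiss [GW]. They prescribe every storey of a distal tower and use Baire category to exclude unintended relations between storeys. We do the same for spectral data.

As in Ageev's work [A], multiplicity is forced by an auxiliary metabelian symmetry group. Here each storey has its own group, and *this group is not required to lift to the higher storeys*. Therefore one storey imposes no divisibility condition on the next. The matching upper bounds come from explicit nonergodic models with discrete spectrum (Section 4).

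To obtain mixing we use a uniform topology of Alpern–Tikhonov type [T1]. A multiplicity bound for a convex combination of invariant measures can be checked two summands at a time, and changing two summands of small weight is a uniformly small perturbation (Section 5). This argument is modelled on the use of Mazur's convexity argument for Rajchman measures by Kechris and Louveau [KeL]. For Theorem B we insert the same models into the Anosov–Katok scheme [AK].

**Notation.** We write $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=\exp(2\pi it)$, and regard characters as homomorphisms to $\mathbb T$. Spectral measures on $\widehat G$ are denoted by $\sigma_f$ and $\sigma_{f,f'}$. The norm of a measure is its total variation, and $\wedge$ denotes the minimum of two measures.

## 2. A space of symmetric processes

### 2.1. The groups

**Lemma 1.** *There are a prime $p$ and a group $L\in\{\mathbb T,\frac1p\mathbb Z/\mathbb Z\}$ such that $W=L^{\mathbb N}$ has the following property. Let $D\le\widehat G$ be countable, $\mathcal U$ a finite set, $K\subset G$ compact, and $V$ a neighbourhood of $0$ in $W$. Then there are continuous homomorphisms $\alpha_u:G\to W$, $u\in\mathcal U$, with $\alpha_u(K)\subset V$, such that*

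$$D\oplus\bigoplus_{u\in\mathcal U}\widehat W\longrightarrow\widehat G,\qquad(\chi,(\eta_u))\longmapsto\chi+\sum_u\eta_u\circ\alpha_u$$

*is injective. For $G=\mathbb Z$ we may take $L=\mathbb T$ and $p=2$.*

*Proof.* We choose the countably many coordinates of the $\alpha_u$ one after another. So let $D'\le\widehat G$ be countable and let $V'$ be a neighbourhood of $0$ in $\widehat G$. It suffices to find $\chi\in V'$ with $\langle\chi\rangle\cap D'=0$, of order $p$ if $L$ is finite and of infinite order if $L=\mathbb T$.

Suppose that $\widehat G[p]=\{\chi:p\chi=0\}$ is uncountable for some prime $p$. Take $L=\frac1p\mathbb Z/\mathbb Z$. Countably many translates of $V'\cap\widehat G[p]$ cover $\widehat G[p]$, so this intersection is uncountable. Any of its elements outside $D'$ will do.

Otherwise take $L=\mathbb T$ and $p=2$. Multiplication by each positive integer is countable-to-one on $\widehat G$, so only countably many characters have a positive multiple in $D'$. But $V'$ is uncountable, because $\widehat G$ is locally compact and not discrete. ∎

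Fix $p$, $L$ and $W$. Let $C_k$ be cyclic of order $n_k$ if $n_k<\infty$, and let $C_k=\bigoplus_{\mathbb N}\mathbb Z/2$ otherwise. We write $C_k$ multiplicatively. Put

$$A_k=\bigoplus_{C_k\times\mathbb N}\mathbb Z/p,\qquad H_k=A_k\rtimes C_k,$$

where $C_k$ acts by translating the first index. This action is written $a\mapsto c(a)$.

Let $C_{k,m}=C_k$ if $C_k$ is finite, and let $C_{k,m}$ be the sum of the first $m$ summands otherwise. With $[m]=\{1,\dots,m\}$, put

$$A_{k,m}=\bigoplus_{C_{k,m}\times[m]}\mathbb Z/p,\qquad H_{k,m}=A_{k,m}\rtimes C_{k,m}.$$

The finite groups $H_{k,m}$ increase to $H_k$.

Let $\mathcal B_k$ be the family consisting of $A_k$ and the subgroups $B_c=\{c(a)-a:a\in A_k\}$, for $1\ne c\in C_k$. All its members are infinite.

### 2.2. The processes

Let $\Sigma_k=\{0,1\}^{H_k\times\mathbb N}$, with the action $(hz)(y,i)=z(h^{-1}y,i)$ of $H_k$. Put $\Sigma=\prod_k\Sigma_k$. We call the coordinates of $\Sigma_k$ the *bits of level $k$*.

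A *process* is a stationary family of random variables indexed by $G$ that is continuous in probability. Let $\mathcal P$ be the convex set of laws of $\Sigma$-valued processes $\xi=(\xi_1,\xi_2,\dots)$ such that

$$(\xi_1,\dots,\xi_{k-1},h\xi_k)\overset{\rm law}=(\xi_1,\dots,\xi_{k-1},\xi_k)\qquad(k\ge1,\ h\in H_k).\tag{1}$$

Here $h$ is applied at all times simultaneously. Condition (1) does not involve the levels above $k$.

The *window $m$* consists of the bits indexed by $H_{k,m}\times[m]$, for $k\le m$. These bits form a finite alphabet $\Sigma_{[m]}$. An *$m$-process* is a $\Sigma_{[m]}$-valued process satisfying (1) for $k\le m$ and $h\in H_{k,m}$. If $\xi$ has law in $\mathcal P$, its restriction $\xi_{[m]}$ to the window is an $m$-process.

Fix a countable dense subgroup $G_0\le G$. We regard laws as measures on the compact metrizable space $\Sigma^{G_0}$. A $G_0$-stationary law whose bits are continuous in probability extends uniquely to a process on $G$. Each $\mu\in\mathcal P$ defines a continuous action of $G$ on its measure algebra, and hence a probability-preserving action by Mackey's point realization theorem [M]. Let $U$ be its Koopman representation.

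Let $\mathcal F_k$ be the factor generated by the first $k$ levels, and define $\mathcal H_k$ as in $(\star)$. By (1), the group $H_k$ acts unitarily on $L^2(\mathcal F_k)$. It commutes with $U$ and fixes $L^2(\mathcal F_{k-1})$ pointwise.

A *test function* is a $\mathbb Q(i)$-valued function of finitely many bits at finitely many times in $G_0$. Let $\mathcal T$ be the countable set of test functions, and let $\mathcal T_k$ consist of those depending only on levels $\le k$. For $B\in\mathcal B_k$ put

$$\mathcal T_k(B)=\operatorname{span}_{\mathbb Q(i)}\{f-f\circ b:f\in\mathcal T_k,\ b\in B\},\qquad\mathcal T_k^\circ=\mathcal T_k(A_k).$$

The closure of $\mathcal T_k(B)$ is the orthocomplement in $L^2(\mathcal F_k)$ of the $B$-invariant vectors. In particular it lies in $\mathcal H_k$.

Call $f\in\mathcal T_k^\circ$ *visible in window $m$* if $k\le m$, $f$ depends only on that window, and the average of $f$ over $A_{k,m}$ is zero. This holds for all large $m$.

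### 2.3. Two topologies

For $f\in\mathcal T$ put $\gamma_f^\mu(g)=\langle U_gf,f\rangle_{L^2(\mu)}$. This is affine in $\mu$. We use two metrizable topologies on $\mathcal P$:

* the *weak topology* is locally uniform convergence of every $\gamma_f$;
* the *uniform topology* is uniform convergence on $G$ of every $\gamma_f$.

By polarization, the cross-correlations and the means $\mu(f)$ are weakly continuous.

We use Lévy's continuity theorem in the following form. If the Fourier transforms of a sequence of finite positive measures on $\widehat G$ converge pointwise to that of such a measure, then they converge locally uniformly, and the measures converge against bounded continuous functions. Thus $\sigma_{f,f'}^\mu$ depends weakly continuously on $\mu$. Also, convergence of the finite-dimensional distributions of a sequence of $m$-processes to those of an $m$-process gives locally uniform convergence of $\gamma_f$, for every $f$ depending on window $m$.

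Let $\mathcal P_{\rm mix}$ be the set of mixing laws in $\mathcal P$. These are the $\mu$ with $\gamma_f^\mu(g)\to|\mu(f)|^2$ as $g\to\infty$, for all $f\in\mathcal T$.

**Lemma 2.** *$\mathcal P_{\rm mix}$ is completely metrizable in the uniform topology.*

*Proof.* Let $\mu_j\in\mathcal P_{\rm mix}$, and suppose that each sequence $(\gamma_f^{\mu_j})_j$ is uniformly Cauchy. The means of all test functions converge. So $\mu_j$ converges to a $G_0$-stationary measure $\mu$ on $\Sigma^{G_0}$ satisfying (1).

The correlations of $\mu$ on $G_0$ are restrictions of the continuous functions $\lim_j\gamma_f^{\mu_j}$. Hence its bits are continuous in probability, $\mu\in\mathcal P$, and $\mu_j\to\mu$ uniformly. The mixing condition passes to uniform limits. ∎

### 2.4. A functional that detects multiplicity

Let $\mathbf M$ be a finite measure on $\widehat G$ with values in the positive semidefinite matrices of a fixed size. Define

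$$\Phi(\mathbf M)=\int\lambda_{\min}\Big(\frac{d\mathbf M}{d\rho}\Big)\,d\rho,$$

where $\rho$ is any finite measure with $\operatorname{tr}\mathbf M\ll\rho$. For example, $\Phi(\operatorname{diag}(\sigma,\sigma'))=\|\sigma\wedge\sigma'\|$.

**Lemma 3.**

1. *$\Phi$ is upper semicontinuous for convergence against bounded continuous functions.*
2. *$\Phi(\sum_i\mathbf M_i)\le\sum_i\Phi(\mathbf M_i)+\sum_{i<j}\|\operatorname{tr}\mathbf M_i\wedge\operatorname{tr}\mathbf M_j\|$ for finite sums.*
3. *A unitary representation of $G$ has multiplicity at most $n$ if and only if $\Phi\big((\sigma_{f_a,f_b})_{0\le a,b\le n}\big)=0$ for all $f_0,\dots,f_n$. It suffices to check this on a countable dense set of vectors.*

*Proof.* (1) Let $\mathcal D$ be the compact convex set of positive semidefinite matrices of trace one. Then $\Phi(\mathbf M)$ is the minimum of $\int\operatorname{tr}(P\,d\mathbf M)$ over Borel maps $P:\widehat G\to\mathcal D$. The infimum over continuous $P$ is the same: approximate $P$ in $L^1(\rho)$ by continuous Hermitian matrix functions, and compose with the nearest-point retraction onto $\mathcal D$. So $\Phi$ is an infimum of continuous functionals.

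(2) Let $\mathbf m_i$ be the densities at a given point, with traces $t_i$. Choose $i$ with $t_i$ largest. Then

$$\lambda_{\min}\Big(\sum_j\mathbf m_j\Big)\le\lambda_{\min}(\mathbf m_i)+\sum_{j\ne i}t_j=\lambda_{\min}(\mathbf m_i)+\sum_{j\ne i}\min(t_i,t_j).$$

Bound the right side by the full sums and integrate.

(3) In the direct integral decomposition, the density is the Gram matrix of the fibre vectors $f_a(\chi)$. Its least eigenvalue vanishes exactly when these vectors are dependent. A countable dense set of vectors spans a dense subspace of almost every fibre. ∎

### 2.5. The requirements

We impose countably many requirements on $\mu\in\mathcal P$. Throughout, $\varepsilon$ ranges over the positive rationals. The *structural requirements* are:

* **(R1)** Given $k$, $B\in\mathcal B_k$, $f\in\mathcal T_k$ and $\varepsilon$: some element of $\mathcal T_{k-1}+\mathcal T_k(B)$ is at distance less than $\varepsilon$ from $f$ in $L^2(\mu)$.
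* **(R2)** Given $k$: some $f\in\mathcal T_k^\circ$ is nonzero in $L^2(\mu)$.
* **(R3)** Given a member $K$ of a fixed countable family of compact sets with union $G\setminus\{0\}$: for each $g\in K$, some $f\in\mathcal T$ has $U_gf\ne f$.

The *spectral requirements* have the form $\Psi(\mu)<\varepsilon$, where $\Psi$ is one of the following. Here $\kappa$ is a fixed probability measure equivalent to Haar measure on $\widehat G$.

* **(S1)** $\Psi=\Phi((\sigma_{f_a,f_b})_{a,b})$, where $n_k<\infty$ and $f_0,\dots,f_{n_k}\in\mathcal T_k^\circ$.
* **(S2)** $\Psi=\|\sigma_f\wedge\sigma_{f'}\|$, where $f\in\mathcal T_k^\circ$, $f'\in\mathcal T_l^\circ$ and $k\ne l$.
* **(S3)** $\Psi=\|\sigma_f\wedge\kappa\|$, where $f\in\mathcal T_k^\circ$.

Each requirement defines a weakly open set. For (R3) this follows from the compactness of $K$, and for the spectral requirements from Lemma 3(1).

For fixed $k$ and $B$, all the requirements (R1) hold if and only if $\mathcal H_k$ has no nonzero $B$-invariant vector. Indeed, these vectors form the orthocomplement of $\mathcal T_{k-1}+\mathcal T_k(B)$ in $L^2(\mathcal F_k)$.

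**Proposition 4.** *If $\mu$ satisfies all requirements (R1), (R2), (S1) and (S2), then $(\star)$ holds.*

*Proof.* By (R1), $\mathcal T_k^\circ$ is dense in $\mathcal H_k$, and this space is nonzero by (R2). By (S2), the spectral types are mutually singular. By (S1) and Lemma 3(3), the multiplicity on $\mathcal H_k$ is at most $n_k$.

For the lower bound, let $\Pi$ be the projection-valued measure on $\widehat{A_k}$ given by the action of $A_k$ on $\mathcal H_k$. The characters fixed by $c\ne1$ form the annihilator of $B_c$. The corresponding projection is onto the $B_c$-invariant vectors, so it vanishes by (R1). Thus $\Pi$ is carried by the set on which $C_k$ acts freely.

Let $\Delta$ be a Borel fundamental domain for the finite group $C_{k,m}$ on this set. Then

$$\mathcal H_k=\bigoplus_{c\in C_{k,m}}\Pi(c\Delta)\mathcal H_k.$$

The summands are $G$-invariant. They are permuted transitively by unitaries commuting with $G$, so they carry equivalent representations. Hence the multiplicity is at least $|C_{k,m}|$ almost everywhere for the maximal spectral type of $\mathcal H_k$. Let $m\to\infty$. ∎

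## 3. Extending from a window

**Lemma 5.** *Every $m$-process $\zeta$ is, in law, the restriction to window $m$ of some $\mu\in\mathcal P$ satisfying all requirements (R1)–(R3).*

*If $G=\mathbb Z$ and $\zeta$ has $q$-periodic paths, there is also an extension with $q$-periodic paths satisfying all requirements (R1) and (R2).*

*Proof.* Let $\beta$ be the indicator of positivity of a centred real stationary Gaussian process whose spectral measure has full support in $\widehat G$. Then $\beta(0)$ is a fair bit, and $\Pr(\beta(g)\ne\beta(0))>0$ for every $g\ne0$. In the periodic case, let $\beta$ instead be a fair bit that is constant in time.

We construct the levels successively, by a relative form of coinduction. Suppose that the levels below $k$ have been constructed. Divide the bits of level $k$ into *blocks*, and fill different blocks conditionally independently given the earlier levels, as follows.

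* If $k\le m$, each set $tH_{k,m}\times[m]$ is a block, where $t$ runs through left coset representatives including $1$. Identify it with $H_{k,m}\times[m]$ using $t$. Fill it according to the conditional law of the process $\zeta_k$ given $(\zeta_1,\dots,\zeta_{k-1})$, evaluated at the window part of the earlier levels.
* Every remaining bit is a block by itself. Fill it with an independent copy of $\beta$.

By uniqueness of disintegration, the conditional laws in the first item are $G_0$-equivariant. By (1), they are almost surely $H_{k,m}$-invariant. So the resulting law is stationary. It satisfies (1), because an element of $H_k$ permutes the blocks and acts within the large blocks by elements of $H_{k,m}$. Each bit has the law of $\beta$ or of a bit of $\zeta$. This gives continuity in probability, and periodicity in the periodic case. The window has the law of $\zeta$.

Let $f\in\mathcal T_k$ and $f^0=f-\mathbb E(f\mid\mathcal F_{k-1})$. For all but finitely many $h\in H_k$, the functions $f$ and $f\circ h$ involve disjoint sets of blocks of level $k$. For these $h$, conditional independence gives $\langle f^0\circ h,f^0\rangle=0$. By density, all matrix coefficients of $H_k$ on $\mathcal H_k$ vanish at infinity. Hence no infinite subgroup has a nonzero invariant vector, which gives (R1).

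The copies of $\beta$ give (R2) and, in the Gaussian case, (R3). ∎

Every basic uniform neighbourhood is determined by a single window. Hence:

**Corollary 6.** *Each structural requirement defines a uniformly dense subset of $\mathcal P$.*

## 4. Models with discrete spectrum

Fix $m$. For each $k\le m$, embed the finite elementary $p$-group $A_{k,m}$ in $W$. Let $H_{k,m}$ act on $X_k=C_{k,m}\times W$ by

$$c'\cdot(c,w)=(c'c,w),\qquad a\cdot(c,w)=(c,\,w+c^{-1}(a)).\tag{2}$$

This action is free and preserves Haar measure. Put $X=X_1\times\dots\times X_m$.

**Lemma 7.** *Let $\zeta$ be an $m$-process and let $I\subset G$ be finite. There is a measurable map $\omega=(\omega_1,\dots,\omega_m):X\to\Sigma_{[m]}^I$ with the law of $\zeta|_I$, such that $\omega_k$ depends only on the coordinates in $X_1,\dots,X_k$ and is equivariant for the action of $H_{k,m}$ on $X_k$.*

*Proof.* A free action of a finite group has a measurable fundamental domain. As $X_k$ is nonatomic, it is therefore equivariantly isomorphic to $H_{k,m}\times[0,1]$. Write $(h_k,s_k)$ for these coordinates.

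Suppose that $\omega_{<k}$ has been defined. Choose a map $\psi_k(\omega_{<k},\cdot)$ sending Lebesgue measure to the conditional law of $\zeta_k|_I$ given $\zeta_{<k}|_I=\omega_{<k}$. This law is $H_{k,m}$-invariant. So $\omega_k=h_k\psi_k(\omega_{<k},s_k)$ has the required properties. ∎

We need the Rokhlin lemma for $G$ in the following standard form. See [OW]; it also follows by applying [CFW] to a cross-section.

> For a free probability-preserving action of $G$ on a standard space $Q$, there are measurable maps $r_j:Q\to G$ such that, for each $g\in G$,
> $$r_j(gx)-r_j(x)\longrightarrow g\quad\text{in probability}.\tag{3}$$

For $G=\mathbb Z$, take the height in a Rokhlin tower. By approximation in measure, we may assume that each $r_j$ has finite range.

**Proposition 8.** *Let $\zeta$ be an $m$-process and let $D_0\subset\widehat G$ be countable. Then $\zeta$ is the limit, in finite-dimensional distributions, of a sequence of $m$-processes $\zeta'$ with the following property.*

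*There are pairwise disjoint countable sets $\Lambda_1,\dots,\Lambda_m\subset\widehat G\setminus D_0$ such that, for each $k\le m$, the space of vectors in $L^2(\zeta'_1,\dots,\zeta'_k)$ with zero $A_{k,m}$-average is spanned by eigenfunctions. Their eigenvalues lie in $\Lambda_k$ and have multiplicity at most $n_k$ in this space.*

*Proof.* **The model.** Choose a countable dense subgroup $D\le\widehat G$ containing $D_0$. Let $Q$ be the compact dual of the discrete group $D$. The natural homomorphism $G\to Q$ is injective, so $G$ acts freely on $Q$ by translations. Take $r=r_j$ from (3), and take $\omega$ from Lemma 7 with $I=r(Q)$.

Let $\mathcal U$ be the finite set of words $(c_1,\dots,c_l)$, where $0\le l<m$ and $c_i\in C_{i,m}$. Take homomorphisms $\alpha_u$, $u\in\mathcal U$, from Lemma 1. Define an action on $Y=Q\times X$ by

$$T_g\big(x,(c_k,w_k)_{k\le m}\big)=\big(gx,\ (c_k,\ w_k+\alpha_{(c_1,\dots,c_{k-1})}(g))_{k\le m}\big).\tag{4}$$

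The essential feature is that the rotation of $w_k$ depends on all of $c_1,\dots,c_{k-1}$, but not on $c_k$. Consequently the action (2) of $H_{k,m}$ commutes with $T$ on the factor $Y_k=Q\times X_1\times\dots\times X_k$.

For $(x,z)\in Q\times X$, set

$$\zeta'(0)(x,z)=\omega(z)(r(x)),\qquad\zeta'(g)=\zeta'(0)\circ T_g.$$

The first $k$ levels of $\zeta'$ are defined on $Y_k$. There, $h\in H_{k,m}$ fixes the earlier levels and sends $\zeta'_k$ to $h\zeta'_k$. Thus $\zeta'$ is an $m$-process.

**Approximation.** Let $K_j$ be compact sets increasing to $G$. The finite-valued map $\omega$ was chosen before the $\alpha_u$. Translation on $W^m$ is continuous in measure, so Lemma 1 allows us to arrange that

$$\Pr(\omega\circ T_g\ne\omega)<1/j\qquad(g\in K_j).$$

Fix $g_1,\dots,g_s\in G$. With probability tending to one as $j\to\infty$, we have $\zeta'(g_i)=\omega(z)(r(g_ix))$ for all $i$. Given $x$, stationarity shows that the latter tuple has the law of

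$$\big(\zeta(r(g_ix)-r(x))\big)_{i\le s}.$$

By (3) and continuity in probability, the finite-dimensional distributions of $\zeta'$ converge to those of $\zeta$.

**The spectrum.** The space $L^2(Y_k)$ has the orthogonal basis

$$\mathbf 1_{\{(c_1,\dots,c_k)\}}\cdot e(\chi(x))\prod_{l\le k}e(\eta_l(w_l)),\qquad\chi\in D,\quad\eta_l\in\widehat W.\tag{5}$$

The function (5) is an eigenfunction with eigenvalue

$$\chi+\sum_{l\le k}\eta_l\circ\alpha_{(c_1,\dots,c_{l-1})}.\tag{6}$$

If $\eta_k=0$, it is $A_{k,m}$-invariant. So the space in the statement embeds equivariantly in the closed span of the functions (5) with $\eta_k\ne0$. Let $\Lambda_k$ be the set of their eigenvalues.

By Lemma 1, an element (6) determines its component in $D$ and its component at every word $u$. If $\eta_k\ne0$, the longest word with a nonzero component is $(c_1,\dots,c_{k-1})$. Thus the eigenvalue lies outside $D$, and it determines $k$, the word $(c_1,\dots,c_{k-1})$, the character $\chi$, and all the $\eta_l$. Only $c_k$ remains free. So the $\Lambda_k$ are disjoint, and the multiplicities are at most $|C_{k,m}|\le n_k$. ∎

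For a functional $\Psi$ of type (S1), (S2) or (S3), let $\tau^\mu$ be the sum of the measures $\sigma_f^\mu$ over the test functions occurring in $\Psi$.

**Corollary 9.** *For every such $\Psi$ and every $\delta>0$, the set*

$$O_\delta=\{(\nu,\nu'):\ \Psi(\nu)<\delta,\ \Psi(\nu')<\delta,\ \|\tau^\nu\wedge\tau^{\nu'}\|<\delta\}$$

*is weakly open and dense in $\mathcal P\times\mathcal P$.*

*Proof.* Openness follows from Lemma 3(1). Fix basic weak neighbourhoods of two laws. Choose $m$ so that these neighbourhoods are determined by window $m$ and the functions occurring in $\Psi$ are visible in it.

Apply Proposition 8 to the window of the first law. Then apply it to the window of the second, taking for $D_0$ the union of the sets $\Lambda_k$ just obtained. Extend both approximants by Lemma 5. For the resulting pair all three quantities vanish. In case (S3) this uses the fact that $\kappa$ has no atoms. ∎

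## 5. Mixing, and the proof of Theorem A

**Lemma 10.**

1. *$\mathcal P_{\rm mix}$ is weakly dense in $\mathcal P$.*
2. *Let $O\subset\mathcal P$ be weakly open, and suppose that its uniform closure contains $\mathcal P_{\rm mix}$. Then $O\cap\mathcal P_{\rm mix}$ is uniformly open and dense in $\mathcal P_{\rm mix}$.*

*Proof.* Let $(F_j)$ be a Følner sequence of compact sets of positive Haar measure. The functions

$$\pi_j(g)=\frac{|F_j\cap(g+F_j)|}{|F_j\cup(g+F_j)|}$$

are continuous and tend to $1$ locally uniformly.

Let $\nu\in\mathcal P$. Take a Poisson point process on $G\times[0,\infty)$ whose intensity is Haar measure times Lebesgue measure. Attach to each point $y$ an independent process $\xi^y$ with law $\nu$. Let $\ell(g)$ be the lowest Poisson point in $(g+F_j)\times[0,\infty)$, so that $\Pr(\ell(g)=\ell(0))=\pi_j(g)$. Let $\nu_j$ be the law of

$$g\longmapsto\xi^{\ell(g)}(g).$$

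This family is stationary and continuous in probability. It satisfies (1), because it does so conditionally on the Poisson points. Its restrictions to finite sets $I$ and $I'$ are independent whenever $I+F_j$ and $I'+F_j$ are disjoint. Hence $\nu_j\in\mathcal P_{\rm mix}$.

Let $f\in\mathcal T$ depend on the times in a finite set $I\ni0$. Outside an event of probability at most $2\sum_{s\in I}(1-\pi_j(s))$, the map $\ell$ is constant on $I$ and constant on $g+I$. When this holds, the conditional expectation of $(U_gf)\bar f$ given the Poisson points equals $\gamma_f^\nu(g)$ if $\ell(g)=\ell(0)$, and $|\nu(f)|^2$ otherwise. Therefore

$$\gamma_f^{\nu_j}=\pi_j\gamma_f^\nu+(1-\pi_j)|\nu(f)|^2+o(1)\quad\text{uniformly on }G.\tag{7}$$

In particular $\nu_j\to\nu$ weakly, which proves the first assertion.

For the second, openness is clear. Fix $\mu\in\mathcal P_{\rm mix}$, a finite set $\mathcal S\subset\mathcal T$, and $\theta>0$. By hypothesis there is $\nu\in O$ such that

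$$\|\gamma_f^\nu-\gamma_f^\mu\|_\infty<\theta,\qquad\big||\nu(f)|^2-|\mu(f)|^2\big|<\theta\qquad(f\in\mathcal S).$$

Since $\mu$ is mixing,

$$\gamma_f^\mu=\pi_j\gamma_f^\mu+(1-\pi_j)|\mu(f)|^2+o(1)\quad\text{uniformly on }G.$$

Subtract this from (7). For large $j$ we get $\|\gamma_f^{\nu_j}-\gamma_f^\mu\|_\infty<\theta$ for all $f\in\mathcal S$. Also $\nu_j\in O$ for large $j$, because $O$ is weakly open. ∎

The next lemma turns weak density for pairs into uniform approximation.

**Lemma 11.** *Let $\mu\in\mathcal P_{\rm mix}$ and let $\mathcal N$ be a uniform neighbourhood of $\mu$ in $\mathcal P$. There is $N$ such that, for every weakly open dense $O\subset\mathcal P\times\mathcal P$, there are $\mu_1,\dots,\mu_N\in\mathcal P$ with*

$$(\mu_i,\mu_j)\in O\quad(i<j),\qquad\frac1N\sum_i\mu_i\in\mathcal N.$$

It is important that $N$ does not depend on $O$.

*Proof.* We may suppose that $\mathcal N=\{\nu:\|\gamma_f^\nu-\gamma_f^\mu\|_\infty<\theta\text{ for }f\in\mathcal S\}$, with $\mathcal S$ finite. Let $b=\max_{f\in\mathcal S}\|f\|_\infty^2$. Choose $N\ge2$ with $4b/N<\theta/2$. Put $P=\binom N2$ and $\theta'=\theta/(2P)$.

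Start with $\mu_1=\dots=\mu_N=\mu$ and $K_0=\varnothing$. We treat the pairs $i<j$ one at a time, in steps $t=1,\dots,P$.

At step $t$, replace the current pair $(\mu_i,\mu_j)$ by a weakly close pair in $O\cap\mathcal P_{\rm mix}^2$. This set is weakly dense by Lemma 10. Let $\Delta_{t,f}$ be the resulting change in $\frac1N\sum_l\gamma_f^{\mu_l}$. Then $\|\Delta_{t,f}\|_\infty\le4b/N$. All the $\mu_l$ are mixing, so $\Delta_{t,f}$ has a limit at infinity, namely the change in $\frac1N\sum_l|\mu_l(f)|^2$.

Taking the new pair close enough to the old one, we ensure that:

* all pairs treated earlier remain in $O$;
* $|\Delta_{t,f}|<\theta'$ on $K_{t-1}$, for $f\in\mathcal S$;
* $|\lim_{g\to\infty}\Delta_{t,f}(g)|<\theta'$, for $f\in\mathcal S$.

Then choose a compact set $K_t\supset K_{t-1}$ outside which $|\Delta_{t,f}|<\theta'$ for all $f\in\mathcal S$.

At the end, all pairs lie in $O$. Each $g\in G$ belongs to at most one of the sets $K_t\setminus K_{t-1}$. Hence

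$$\Big\|\sum_t\Delta_{t,f}\Big\|_\infty\le\frac{4b}N+P\theta'<\theta\qquad(f\in\mathcal S).\qquad∎$$

**Proof of Theorem A.** We claim that the set defined by each requirement has $\mathcal P_{\rm mix}$ in its uniform closure. For the structural requirements this is Corollary 6.

Consider a spectral requirement $\Psi<\varepsilon$. For any $\mu_1,\dots,\mu_N\in\mathcal P$,

$$\Psi\Big(\frac1N\sum_i\mu_i\Big)\le\sum_i\Psi(\mu_i)+\sum_{i<j}\|\tau^{\mu_i}\wedge\tau^{\mu_j}\|.\tag{8}$$

For (S1) and (S2) this follows from Lemma 3(2), since spectral measures of test functions are affine in the law. For (S3) it follows from the subadditivity of $\sigma\mapsto\|\sigma\wedge\kappa\|$.

Given $\mu\in\mathcal P_{\rm mix}$ and a uniform neighbourhood $\mathcal N$ of $\mu$, take $N$ from Lemma 11. Apply that lemma to the set $O_\delta$ of Corollary 9, with $\delta=\varepsilon/N^2$. The resulting average lies in $\mathcal N$, and it satisfies $\Psi<\varepsilon$ by (8). This proves the claim.

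By Lemma 10, each requirement now holds on a uniformly open dense subset of $\mathcal P_{\rm mix}$. This space is nonempty, since it contains the zero process. By Lemma 2 and Baire's theorem, a generic $\mu\in\mathcal P_{\rm mix}$ satisfies all the requirements.

The action defined by such a $\mu$ is mixing, and it satisfies $(\star)$ by Proposition 4. Its spectrum is singular by (S3), and it is faithful by (R3). Finally, since $G$ is abelian, the stabilizer of a point is a measurable invariant function with values in the closed subgroups of $G$. By ergodicity it is almost everywhere constant, and by faithfulness it is trivial. So the action is free. ∎

## 6. Proof of Theorem B

Now $G=\mathbb Z$, $p=2$ and $W=\mathbb T^{\mathbb N}$. The weak topology on $\mathcal P$ is the usual weak* topology, and $\mathcal P$ is closed among the shift-invariant measures.

Normalize the volume of $M$. Dividing by a finite kernel, we may assume that the circle action $(R_t)_{t\in\mathbb T}$ is effective. Let $\mathrm{Diff}$ be the Polish group of volume-preserving $C^\infty$ diffeomorphisms of $M$.

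### 6.1. Preliminaries

We use two standard facts.

* **(F1)** $M$ has an invariant open set of full measure that is equivariantly diffeomorphic, by a volume-preserving map, to $\mathbb T\times(0,1)^{d-1}$ with the circle rotating the first coordinate [FK, FSW].
* **(F2)** For $d\ge2$, every measure-preserving automorphism of an open $d$-dimensional box is a limit in measure of compactly supported volume-preserving $C^\infty$ diffeomorphisms [AK, BG].

**Lemma 12.** *Every measure-preserving automorphism of $M$ commuting with $R_{1/q}$ is a limit in measure of elements of $\mathrm{Diff}$ commuting with $R_{1/q}$.*

*Proof.* Use the coordinates $(x,y)$ of (F1), and let $\Delta=(0,1/q)\times(0,1)^{d-1}$. The automorphisms that are such limits form a group $\mathcal Z$.

By (F2) and equivariant extension, $\mathcal Z$ contains every automorphism that commutes with $R_{1/q}$ and preserves $\Delta$. It also contains every shear $(x,y)\mapsto(x+\phi(y),y)$ with $\phi$ measurable and taking values in $\{0,\frac1q,\dots,\frac{q-1}q\}$. To see this, approximate $\phi$ in measure by smooth compactly supported functions.

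Any automorphism commuting with $R_{1/q}$ is the product of one that preserves $\Delta$ and a map $z\mapsto R_{\psi(z)}z$, where $\psi$ is $R_{1/q}$-invariant with values in $\frac1q\mathbb Z/\mathbb Z$. Choose $\phi(y)$ with the same distribution as $\psi$, and an automorphism of $\Delta$ carrying $\psi$ to $\phi$. Its equivariant extension conjugates the second map to a shear. ∎

**Lemma 13.** *Let $S$ and $S'$ generate free probability-preserving $\mathbb Z/q$-actions on nonatomic standard spaces. Let $\zeta,\zeta'$ be finite-valued maps such that $(\zeta\circ S^g)_g$ and $(\zeta'\circ S'^g)_g$ have the same law. Then there is an isomorphism $h$ with $hS=S'h$ and $\zeta'\circ h=\zeta$.*

*Proof.* Partition each space according to names of length $q$. Choose one name from each cyclic orbit of names of positive measure. The two sets with that name have equal measure, and the stabilizer of the name acts freely on both. Match fundamental domains for these two actions by a measure-preserving bijection, and extend equivariantly. ∎

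Let $\mathcal X_0$ be the set of pairs $(S,\xi)$ such that:

* $S$ is conjugate in $\mathrm{Diff}$ to $R_t$ for some rational $t$;
* $\xi:M\to\Sigma$ is measurable, and the law $\mu_{S,\xi}$ of $(\xi\circ S^g)_{g\in\mathbb Z}$ belongs to $\mathcal P$.

Let $\mathcal X$ be the closure of $\mathcal X_0$, with the $C^\infty$ topology for $S$ and convergence in measure for $\xi$. It is a nonempty Polish space. The map $(S,\xi)\mapsto\mu_{S,\xi}$ is weakly continuous from $\mathcal X$ to $\mathcal P$.

**Lemma 14.** *Let $S$ be conjugate in $\mathrm{Diff}$ to $R_t$ with $t$ rational, and suppose that $\zeta:M\to\Sigma_{[m]}$ generates an $m$-process under $S$. Then there is $\xi$ with $(S,\xi)\in\mathcal X_0$ and $\xi_{[m]}=\zeta$, such that $\mu_{S,\xi}$ satisfies all requirements (R1) and (R2).*

*Proof.* Let $q$ be the order of $S$, and take the $q$-periodic extension from Lemma 5. Its product with the rotation of $\mathbb Z/q$ and the identity of $[0,1]$ is a free $\mathbb Z/q$-action on a nonatomic space. Transport the extended process to $M$ by Lemma 13. ∎

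### 6.2. Density of the requirements

On $\mathcal X$ we impose (R1), (R2), (S1), (S2) and two further countable families:

* **(R4)** Given $\varepsilon$ and a set $B$ from a countable dense family in the measure algebra of $M$: some test function of the process $(\xi\circ S^g)_g$ is at distance less than $\varepsilon$ from $\mathbf 1_B$ in $L^2(M)$.
* **(S4)** $\Psi<\varepsilon$, where $\Psi=\max_{\chi\in\mathbb T}\sigma_f(\{\chi\})$ and $f\in\mathcal T_k^\circ$.

The mass of the largest atom is upper semicontinuous on finite measures on $\mathbb T$. So all these requirements define open subsets of $\mathcal X$. To prove that they are dense, it suffices to approximate a point $(S,\xi)\in\mathcal X_0$.

For (R1) and (R2), apply Lemma 14 to $\xi_{[m]}$ with $m$ large. For (R4), keep the first $m$ levels of $\xi$ and replace every bit of every higher level by $\mathbf 1_B$. This preserves (1), because $H_k$ fixes constant configurations.

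**Lemma 15.** *Each requirement $\Psi<\varepsilon$ of type (S1), (S2) or (S4) is dense in $\mathcal X$.*

*Proof.* Let $(S,\xi)\in\mathcal X_0$. After conjugating, assume that $S=R_s$, where $s$ is rational with reduced denominator $q$. Take $m$ arbitrarily large, with the functions occurring in $\Psi$ visible in window $m$.

**A circle action.** Apply Lemma 7 to the $q$-periodic process generated by $\xi_{[m]}$, with $I=\{0,\dots,q-1\}$ identified with $\mathbb Z/q$. This gives a map $\omega$ on $X$. Choose a measurable $r:\mathbb T\to\mathbb Z/q$ with $r(x+s)=r(x)+1$. Choose $N$ such that $\|f\|_\infty^2/N<\varepsilon/2$ for every $f$ occurring in $\Psi$.

On $Y=\mathbb T\times[N]\times X$, define $\zeta'(x,c_0,z)=\omega(z)(r(x))$ and

$$\rho_t\big(x,c_0,(c_k,w_k)_k\big)=\big(x+t,\ c_0,\ (c_k,\ w_k+qt\,b_{(c_0,\dots,c_{k-1})})_k\big).$$

The integer vectors $b_u\in\mathbb Z^{\mathbb N}$ will be chosen below.

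As in Proposition 8, $\zeta'$ generates an $m$-process under each $\rho_t$. Let $\Psi(t)$ be the value of $\Psi$ for this process. Its law depends continuously on $t$, so $\Psi(t)$ is upper semicontinuous. The map $\rho_s$ moves only $x$. By stationarity, the process for $t=s$ has the same law as the process of $\xi_{[m]}$ under $S$.

**Choice of the frequencies.** Let $f\in\mathcal T_k^\circ$ occur in $\Psi$. Let $f^t\in L^2(Y)$ be $f$ evaluated on the process generated by $\zeta'$ under $\rho_t$. The function $f^s$ depends neither on the $b_u$ nor on $c_0$, and it has zero $A_{k,m}$-average. It therefore expands in the functions

$$\mathbf 1_{\{(c_0,\dots,c_k)\}}\cdot e(jx)\prod_{l\le k}e(\eta_l(w_l)),\qquad j\in\mathbb Z,\quad\eta_l\in\widehat W=\bigoplus_{\mathbb N}\mathbb Z,\quad\eta_k\ne0.\tag{9}$$

Let $\hat f$ be a truncation of this expansion to finitely many values of $(j,\eta_1,\dots,\eta_k)$. It is independent of $c_0$, and $\|\hat f\|_2\le\|f\|_\infty$.

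As a function of the vectors, $\Psi$ is Lipschitz on bounded sets, uniformly over all unitary operators. This follows from $\|\sigma_{f,f'}\|\le\|f\|_2\|f'\|_2$ and the Lipschitz continuity of $\lambda_{\min}$. Moreover, $f^t\to f^s$ in $L^2$ as $t\to s$, for any choice of the $b_u$. We may thus fix the truncations so that the following holds for any choice of the $b_u$: for $t$ sufficiently near $s$, the number $\Psi(t)$ differs by less than $\varepsilon/2$ from the value $\widehat\Psi(t)$ computed from the vectors $\hat f$ and the transformation $\rho_t$.

The map $\rho_t$ multiplies the function (9) by $e(t\lambda)$, where

$$\lambda=j+q\sum_{l\le k}\langle\eta_l,b_{(c_0,\dots,c_{l-1})}\rangle.$$

Regard $\lambda$ as an affine function of the entries of the $b_u$. Since $\eta_k\ne0$, this affine function determines $k$, $c_0,\dots,c_{k-1}$, $j$ and all the $\eta_l$. Only finitely many such affine functions occur in the truncations. Choose the integer entries outside finitely many proper affine subspaces, so that distinct affine functions take distinct values.

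Let $t$ be irrational. Two of the functions (9) occurring in the truncations then have the same eigenvalue only if they have the same level $k$ and differ at most in $c_k$. Hence $\widehat\Psi(t)=0$ in cases (S1) and (S2). In case (S4), each eigenvalue occurs over a single value of $c_0$, so $\widehat\Psi(t)\le\|\hat f\|_2^2/N<\varepsilon/2$.

Thus $\Psi(t)<\varepsilon$ for all irrational $t$ near $s$. By upper semicontinuity,

$$\Psi(t)<\varepsilon\quad\text{for rational }t\text{ arbitrarily close to }s.\tag{10}$$

**Return to the manifold.** The change of coordinates $w_k\mapsto w_k-qx\,b_{(c_0,\dots,c_{k-1})}$ turns $\rho$ into rotation of the first coordinate alone. By (F1), there is therefore a measure isomorphism $\iota:M\to Y$ with $\iota R_t=\rho_t\iota$ for all $t$.

By Lemma 13, there is an automorphism $h$ commuting with $R_s$ such that $\zeta'\circ\iota\circ h=\xi_{[m]}$. By Lemma 12, there is $J\in\mathrm{Diff}$ commuting with $R_s$ such that $\zeta''=\zeta'\circ\iota\circ J$ agrees with $\xi_{[m]}$ outside a set of arbitrarily small measure.

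With $J$ fixed, $S_t=J^{-1}R_tJ$ tends to $S$ in the $C^\infty$ topology as $t\to s$. The process of $\zeta''$ under $S_t$ has the same law as that of $\zeta'$ under $\rho_t$. Choose $t$ as in (10), and extend $\zeta''$ by Lemma 14. This gives a point of $\mathcal X_0$ with $\Psi<\varepsilon$. It can be made arbitrarily close to $(S,\xi)$, because the windows exhaust the bits. ∎

**Proof of Theorem B.** By Baire's theorem, some $(S,\xi)\in\mathcal X$ satisfies all the requirements of this section. By (R4), $\xi$ generates the measure algebra of $M$, so $S$ is isomorphic to the shift with law $\mu_{S,\xi}$. Proposition 4 gives $(\star)$, and hence $\mathcal M(S)=E$. By (S4), the spectrum on every $\mathcal H_k$ is continuous. So $S$ is weakly mixing. ∎

## References

[A] O. N. Ageev, The homogeneous spectrum problem in ergodic theory, *Invent. Math.* 160 (2005).

[AK] D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, *Trans. Moscow Math. Soc.* 23 (1970).

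[BG] Y. Brenier and W. Gangbo, $L^p$ approximation of maps by diffeomorphisms, *Calc. Var. Partial Differential Equations* 16 (2003).

[BL] F. Blanchard and M. Lemańczyk, Measure-preserving diffeomorphisms with an arbitrary spectral multiplicity, *Topol. Methods Nonlinear Anal.* 1 (1993).

[CFW] A. Connes, J. Feldman and B. Weiss, An amenable equivalence relation is generated by a single transformation, *Ergodic Theory Dynam. Systems* 1 (1981).

[D1] A. I. Danilenko, Explicit solution of Rokhlin's problem on homogeneous spectrum and applications, *Ergodic Theory Dynam. Systems* 26 (2006).

[D2] A. I. Danilenko, On new spectral multiplicities for ergodic maps, arXiv:0904.4808.

[D3] A. I. Danilenko, New spectral multiplicities for mixing transformations, arXiv:0908.1640.

[D4] A. I. Danilenko, A survey on spectral multiplicities of ergodic actions, arXiv:1104.1961.

[DL] A. I. Danilenko and M. Lemańczyk, Spectral multiplicities for ergodic flows, arXiv:1008.4845.

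[DS] A. I. Danilenko and A. V. Solomko, Ergodic Abelian actions with homogeneous spectrum, *Contemp. Math.* 532 (2010).

[FK] B. Fayad and A. Katok, Constructions in elliptic dynamics, *Ergodic Theory Dynam. Systems* 24 (2004).

[FSW] B. Fayad, M. Saprykina and A. Windsor, Non-standard smooth realizations of Liouville rotations, *Ergodic Theory Dynam. Systems* 27 (2007).

[GW] E. Glasner and B. Weiss, A generic distal tower of arbitrary countable height over an arbitrary infinite ergodic system, arXiv preprint (2020).

[K] P. Kunde, Smooth diffeomorphisms with homogeneous spectrum and disjointness of convolutions, *J. Mod. Dyn.* 10 (2016).

[KaL] A. Katok and M. Lemańczyk, Some new cases of realization of spectral multiplicity function for ergodic transformations, *Fund. Math.* 206 (2009).

[KeL] A. S. Kechris and A. Louveau, *Descriptive Set Theory and the Structure of Sets of Uniqueness*, Cambridge University Press, 1987.

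[KwL] J. Kwiatkowski, Jr. and M. Lemańczyk, On the multiplicity function of ergodic group extensions. II, *Studia Math.* 116 (1995).

[M] G. W. Mackey, Point realizations of transformation groups, *Illinois J. Math.* 6 (1962).

[O] OpenAI, A smooth three-torus diffeomorphism with simple Lebesgue spectrum, preprint (2026), github.com/openai/math.

[OW] D. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, *J. Analyse Math.* 48 (1987).

[R] V. V. Ryzhikov, Spectral multiplicities and asymptotic operator properties of actions with invariant measure, *Sb. Math.* 200 (2009).

[S] A. V. Solomko, New spectral multiplicities for ergodic actions, arXiv:1109.4367.

[T1] S. V. Tikhonov, A complete metric on the set of mixing transformations, *Sb. Math.* 198 (2007).

[T2] S. V. Tikhonov, Mixing transformations with homogeneous spectrum, *Sb. Math.* 202 (2011).
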